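\documentclass[12pt]{amsart}
\usepackage{amssymb,epigraph}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\Pf}{\operatorname{Pf}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title[Divergence of the critical expansion]{The critical expansion of the Ising susceptibility diverges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82B20; Secondary 30D60, 82B27}

\begin{document}
\begin{abstract}
Near the critical point, the susceptibility of the square lattice Ising model is described by an expansion in powers and logarithms of the reduced temperature. Orrick, Nickel, Guttmann and Perk predicted in 2001 that this expansion diverges. We prove that no convergent series of powers and logarithms is asymptotic to the susceptibility, above or below the critical temperature, for the ferromagnet or the antiferromagnet. The proof places the susceptibility in a quasi-analytic class, so that a convergent expansion would continue it across singularities which accumulate at the critical point.
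\end{abstract}
\maketitle
\setlength{\epigraphwidth}{0.8\textwidth}
\epigraph{\em The presence of natural boundaries has implications for expansions about the physical singularity points $s=\pm1$ that are necessary to understand corrections to scaling.}{W.P. Orrick, B. Nickel, A.J. Guttmann and J.H.H. Perk, 2001.}

\section*{Introduction}

Onsager's free energy and Yang's spontaneous magnetisation $\cM$ are singular at the critical point of the planar Ising model, but each is the sum of a convergent series of powers and logarithms. Scaling theory predicts expansions of this shape for other thermodynamic quantities, without saying whether they converge. We answer this question for the susceptibility
$$\chi=\sum_{x\in\Z^2}e^{iq\cdot x}\bigl(\langle\sigma_0\sigma_x\rangle-\cM^2\bigr).$$
The model is the isotropic nearest-neighbour ferromagnet in zero field, in its plus state, with unit coupling and inverse temperature $\beta$. We take $q=0$ or $q=(\pi,\pi)$. After flipping the spins of one sublattice, the second choice describes the antiferromagnet. The usual variables are
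$$s=\sinh2\beta,\qquad \tau=(s^{-1}-s)/2 .$$

Wu, McCoy, Tracy and Barouch \cite{WMTB} wrote $\chi$ as an infinite sum of multiple integrals and found its leading behaviour at $\tau=0$. From very long series, Orrick, Nickel, Guttmann and Perk \cite{ONGP} arrived at the conjectural expansions
\begin{equation}\label{E::ONGP}
\chi\sim|\tau|^{-7/4}F_\pm+B_{\rm f}\quad(q=0),\qquad \chi\sim B_{\rm af}\quad(q=(\pi,\pi),\ \tau>0).
\end{equation}
Here $\pm$ is the sign of $\tau$, the scaling amplitudes $F_\pm$ are power series in $\tau$, and the short-distance terms have the form
$$B=\sum_{j\ge0}\ \sum_{l\le\sqrt j}b_{j,l}\,\tau^j(\log|\tau|)^l .$$
The computation was extended in \cite{CGNP}.

Following Guttmann and Enting \cite{GE}, Nickel \cite{N1,N2} found that the multiple integrals have singularities which become dense on $|s|=1$, and he conjectured that this circle is a natural boundary of $\chi$ (see the survey \cite{McCoy}). Tracy and Widom proved the analogous statement for the diagonal susceptibility \cite{TW1} and showed that the even integrals have no other singularities on the circle \cite{TW2}. By estimating the singularities nearest to $s=1$, the authors of \cite{ONGP} predicted that \eqref{E::ONGP} diverges. They added that their argument
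\begin{quote}
{\em is at best suggestive that one or the other (or both) of the ``short-distance'' or ``scaling'' sequences are asymptotic.}\hfill\cite[\S3.2]{ONGP}
\end{quote}
Even a proof of Nickel's conjecture would leave this open. A function with a natural boundary may differ from the sum of a convergent series by a flat function, that is, one which is $O(|\tau|^\nu)$ for every $\nu$.

We prove the prediction in the following form (Theorem~\ref{T::main}): {\em on either side of the critical point, and for both values of $q$, no convergent series of powers and logarithms of $|\tau|$ is asymptotic to $\chi$.} Thus in \eqref{E::ONGP} the series $B_{\rm af}$ must diverge, and so must at least one of $F_\pm$ and $B_{\rm f}$, for each sign. The theorem neither uses nor proves the existence of these expansions. We do not decide which of $F_\pm$ and $B_{\rm f}$ diverges, and we do not obtain the growth rate $\Gamma(j/2)$ suggested in \cite{ONGP}.

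The strategy is due to Garay and van Straten \cite{GvS}, who study infinite sums whose poles accumulate at a point along rays. They estimate each summand on its own domain of holomorphy and obtain Gevrey bounds for the sum. Watson's lemma then shows that a convergent expansion would have to represent the sum. This is impossible, because the singularities of the summands do not cancel.

When the singularities lie on two opposite rays, this scheme needs a Gevrey order strictly below $1$. The immediate estimates for the Ising model stop at order $1$. Our main observation is that $\langle\sigma_0\sigma_x\rangle$ can be continued around the critical point, with a bound subexponential in $|x|$, on a disc much larger than the scaling window $|\tau|\le1/|x|$. This lowers the order to $7/8$. To handle logarithms of unbounded degree, we replace Gevrey remainders by holomorphic approximation, as in Bernstein's quasi-analytic classes \cite{Bernstein}. We also use the Phragm\'en--Lindel\"of principle in the logarithmic chart, as Ilyashenko did for Dulac series \cite{Ilyashenko}.

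\subsection*{Content of the paper}
The first section contains two examples which locate the difficulty.\\
In the second section, we recall the form factor expansion, cut the susceptibility into shells and prove a scaling lemma.\\
In the third section, we continue the correlations around the critical point and construct holomorphic approximants of $\chi$.\\
The fourth section shows that Nickel's singularities near the critical point survive the summation.\\
In the fifth section, we prove the quasi-analyticity theorem and deduce the main theorem. An appendix justifies a deformation of contours.

The letters $C$ and $c$ denote large and small positive constants, which may change from line to line.

\section{Flat lattice sums}
The two examples below are not used in the proofs.

\subsection{A natural boundary with a convergent expansion}
For $\Re m>0$, Poisson summation gives
$$\sum_{n\in\Z}\frac{(-1)^n}{\cosh nm}=\frac\pi m\sum_{n\in\Z}\frac1{\cosh\bigl((2n+1)\pi^2/2m\bigr)} .$$
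The left side is the square of a theta function of $e^{-m}$, so the imaginary axis is a natural boundary. The right side is of order $m^{-1}e^{-\pi^2/2m}$ as $m\to0^+$. The asymptotic expansion is therefore zero, and it converges. Observe that the $n$-th summand has poles at distance $\pi/2|n|$ from the origin.

\subsection{Entire summands}
When the summands are entire, a flat sum may be much flatter:
$$\sum_{n\in\Z}(-1)^ne^{-n^2m^2}=\frac{\sqrt\pi}m\sum_{n\in\Z}e^{-(2n+1)^2\pi^2/4m^2}.$$
This is possible only because the sum lives in the narrow sector $|\arg m|<\pi/4$. The susceptibility lives in a half-plane, like the first example, while its summands extend well beyond the distance $1/|x|$, like those of the second. This combination leaves no room for a flat remainder.

\section{Form factors and shells}
\subsection{The temperature plane}
We fix $q$ and one of the two phases. We define $m>0$ and $w$ by
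$$w=s+s^{-1}=2+\frac{m^2}2,\qquad\text{so that}\qquad |\tau|=\frac m{\sqrt2}\Bigl(1+\frac{m^2}8\Bigr)^{1/2}.$$
We work in a small disc $|m|<m_0$, in which the circle $|s|=1$ is the imaginary axis. We set
$$\begin{array}{llll}
\cN=\{1,3,5,\dots\},&\fp=s^{-1}(1-s^4)^{1/4},&\cM^2=0&\text{if }s<1,\\[2pt]
\cN=\{2,4,6,\dots\},&\fp=(1-s^{-4})^{1/4},&\cM^2=\fp&\text{if }s>1.
\end{array}$$
In both cases $\fp/m^{1/4}$ is holomorphic and non-zero at $m=0$.

\subsection{The form factor expansion}
Define $\gamma=\gamma(\theta)$ by
$$2\sinh\frac\gamma2=\Bigl(m^2+4\sin^2\frac\theta2\Bigr)^{1/2},\qquad\text{so that}\qquad\cosh\gamma=w-\cos\theta .$$
For $x=(M,N)$ with $N\ge1$, put $\gamma_j=\gamma(\theta_j)$ and
$$f^{(n)}_x=\frac1{n!}\int_{[-\pi,\pi]^n}\prod_{i<j}H_{ij}^2\prod_{j}\frac{e^{-iM\theta_j-N\gamma_j}\,d\theta_j}{2\pi\sinh\gamma_j},\qquad
H_{ij}=\frac{\sin\frac12(\theta_i-\theta_j)}{\sinh\frac12(\gamma_i+\gamma_j)} .$$

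\begin{theorem}[\cite{WMTB,PT,Yamada,Palmer}]\label{T::ff}
For $m>0$ and $N\ge1$,
$$\langle\sigma_0\sigma_x\rangle-\cM^2=\fp f_x,\qquad f_x:=\sum_{n\in\cN}f_x^{(n)} .$$
Moreover $\prod_{i<j\le n}H_{ij}^2=\det(H_{ij})_{i,j\le n}$ for even $n$.
\end{theorem}
The notation is that of \cite[Appendix A]{TW2} and \cite[\S\S1, 3.1]{ONGP}.

The determinant identity persists under analytic continuation in $m$ and in the $\theta_j$. We apply Hadamard's inequality to it, after setting one variable aside if $n$ is odd. Wherever the $H_{ij}$ are bounded, this gives
\begin{equation}\label{E::Hadamard}
\frac1{n!}\prod_{i<j\le n}|H_{ij}|^2\le\frac{C^n}{\sqrt{n!}} .
\end{equation}
So if the one-particle measure has total variation at most $I$, the sum over $n\ge1$ is at most $CIe^{CI^2}$. We write
$$E(y)=\exp\bigl(C\log^2(2+1/y)-cy\bigr),\qquad \cK=\{(M,N)\in\R^2\setminus\{0\}:|M|\le2N\}.$$

\begin{lemma}\label{L::sector}
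For $x\in\cK\cap\Z^2$, the function $f_x$ is holomorphic in the half-disc $\Re m>0$, $|m|<m_0$. In each sector $|\arg m|\le\pi/2-\eta$ it satisfies $|f_x(m)|\le E(|m||x|)$, with constants depending on $\eta$.
\end{lemma}
\begin{proof}
For real $\theta\in[-\pi,\pi]$, the number $\sinh(\gamma/2)$ lies in the same sector and has modulus comparable to $|m|+|\theta|$. Hence $\Re\gamma\ge c(|m|+|\theta|)$. Since $|\sinh z|\ge\Re z$, the $H_{ij}$ are bounded. With $y=|m||x|$ we have
$$I\le C\int_y^\infty e^{-cz}\frac{dz}z\le C\log(2+1/y)\,e^{-cy},$$
and \eqref{E::Hadamard} applies.
\end{proof}

\subsection{Shells}
We fix $\delta=1/30$ and denote the quarter turn by $\iota$. Choose $\rho\ge0$ supported in the interior of $\cK\cap\{1\le|X|\le2\}$ such that
\begin{gather*}
|\partial^a\rho|\le C^{|a|+1}(a!)^{1+\delta/2}\quad\text{for all multi-indices }a,\\
\frac14\sum_{j=0}^3\psi\circ\iota^j=1,\qquad\text{where }\ \psi(X):=\int_0^\infty\rho(X/R)\frac{dR}R .
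\end{gather*}
A product of Gevrey cut-offs in $|X|$ and $\arg X$ will do. The correlations and the signs $e^{iq\cdot x}$ are invariant under $\iota$. Therefore
\begin{equation}\label{E::S}
\chi=1-\cM^2+\fp S,\qquad S(m):=\sum_{x\ne0}\psi(x)e^{iq\cdot x}f_x(m)=\int_0^\infty G(R,m)\frac{dR}R,
\end{equation}
where the {\em shell}
$$G(R,m):=\sum_x\rho(x/R)\,e^{iq\cdot x}f_x(m)$$
is a finite sum. By Lemma~\ref{L::sector}, $S$ is holomorphic in the half-disc, and in each proper subsector
\begin{equation}\label{E::growthS}
\log|S(m)|\le C\log^2(1/|m|) .
\end{equation}

\subsection{The scaling lemma}
We regard $h=1/R$ as a lattice spacing and put
$$\Psi(h,y):=h^2G(1/h,hy).$$

\begin{lemma}\label{L::scaling}
Let $J$ be a large integer, $K=J^{1+\delta/2}$ and $0<y\le K$. There is a polynomial $Q$ of degree less than $J$ such that
$$|\Psi(h,y)-Q(h)|\le e^{-J}E(y)\qquad\text{for }\ 0<h\le J^{-1-\delta}.$$
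\end{lemma}
\begin{proof}
Put $m=hy$ and $x=X/h$. Restrict every variable in $f_x^{(n)}$ to the interval $2\sinh(\gamma/2)\le hK$. Outside this interval $N\gamma\ge cK$. So, by the proof of Lemma~\ref{L::sector}, the restriction changes $f_x$ by at most $e^{-cK}E(y)$.

On the interval we substitute
$$2\sin(\theta/2)=hy\sinh u,\qquad 2\sinh(\gamma/2)=hy\cosh u .$$
The range of integration becomes $y\cosh u\le K$, which does not depend on $h$. With $c_j=\cos(\theta_j/2)$ and $d_j=\cosh(\gamma_j/2)$, we get
$$\frac{d\theta_j}{\sinh\gamma_j}=\frac{du_j}{c_jd_j},\qquad H_{ij}=\frac{c_j\sinh u_i-c_i\sinh u_j}{d_j\cosh u_i+d_i\cosh u_j}.$$
These expressions are holomorphic in $h$ for $|h|K\le c$. There $c_j$ and $d_j$ are $1+O(|h|^2K^2)$, so $|H_{ij}|\le2$. The exponent is holomorphic too, and
$$-iM\theta-N\gamma=-y\bigl(iX_1\sinh u+X_2\cosh u+O(|h|^2K^2\cosh u)\bigr).$$
On the support of $\rho$ we have $X_2\ge1/\sqrt5$. Hence the real part of the exponent is at most $-\frac14y\cosh u$ for $X$ in a fixed complex neighbourhood of this support. By \eqref{E::Hadamard}, the restricted sum is a function $\tilde f(X,h)$, holomorphic for such $X$ and $h$, and bounded by $E(y)$.

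For real $h>0$, Poisson summation gives
$$h^2\sum_x\rho(hx)e^{iq\cdot x}\tilde f(hx,h)=\sum_{\xi\in q+2\pi\Z^2}\int\rho(X)\tilde f(X,h)e^{i\xi\cdot X/h}dX .$$
By Cauchy's inequalities, $\rho\tilde f/E(y)$ satisfies Gevrey bounds of the same order as $\rho$. So a term with $\xi\ne0$ is at most
$$E(y)\exp\bigl(-c(|\xi|/h)^{1/(1+\delta/2)}\bigr),$$
and for $h\le J^{-1-\delta}$ these terms add up to less than $e^{-2J}E(y)$.

The term $\xi=0$ occurs only if $q=0$. It is holomorphic and bounded by $E(y)$ for $|h|\le c/K$. For $h\le J^{-1-\delta}$, it differs from its Taylor polynomial $Q$ of degree $J-1$ by at most $(CJ^{-\delta/2})^JE(y)$. If $q\neq0$, we take $Q=0$.
\end{proof}

\section{Continuation around the critical point}
In \S\S\ref{SS::pf}--\ref{SS::growth}, $R$ is large and $x$ is a lattice point with $0<|x|\le R$.

\subsection{Pfaffians}\label{SS::pf}
We use the Pfaffian formula of Montroll, Potts and Ward \cite{MPW}, together with a bound on its minors. Let
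$$g_y(m)=\int_{[-\pi,\pi]^2}\frac{2e^{ik\cdot y}}{m^2+\varrho(k)^2}\frac{d^2k}{4\pi^2},\qquad \varrho(k)^2=4\sin^2\frac{k_1}2+4\sin^2\frac{k_2}2,$$
be the Green function of the lattice.

\begin{lemma}\label{L::pf}
For $0<m<m_0$ we have $\langle\sigma_0\sigma_x\rangle=\Pf\sQ$, where $\sQ$ is an antisymmetric matrix of size at most $4R$ with the following properties.
\begin{enumerate}
\item Every principal sub-Pfaffian of $\sQ$ has modulus at most $1$.
\item The rows are indexed by pairs $(y,d)$ with $y\in\Z^2$, $|y|\le3R$ and $1\le d\le4$. Up to a term $0$ or $\pm\lambda(m)$, the entry of index $(y,d),(y',d')$ is
$$\sum_{|z|\le C}\lambda_{dd'z}(m)\,g_{y-y'+z}(m).$$
The functions $\lambda$ and $\lambda_{dd'z}$ are holomorphic at $m=0$ and do not depend on $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a simple lattice path from $0$ to $x$ with $\ell\le2R$ edges.
\begin{itemize}
\item If $s<1$, let $\cE$ be its set of edges. Put $v=\tanh\beta$, $\alpha_0=v$ and $\alpha_1=1-v^2$.
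\item If $s>1$, let $\cE$ be the set of dual edges crossing it, and identify the dual lattice with $\Z^2$. Put $v=e^{-2\beta}$, $\alpha_0=1$ and $\alpha_1=-2v$.
\end{itemize}
In both cases $v<\sqrt2-1$ and $m=(1-2v-v^2)/\sqrt{v(1-v^2)}$, so $v$ is holomorphic at $m=0$.

For edge weights $v'$ in a finite box, let $Z(v')=\sum_{\partial P=\emptyset}\prod_{e\in P}v'_e$. Here $P$ is a set of edges and $\partial P$ is its set of vertices of odd degree. Take $v'_e=v$ outside $\cE$, and on $\cE$ take $v'_e=v+\alpha_1/\alpha_0$, which is $1/v$ or $-v$. The high and low temperature expansions show that $\langle\sigma_0\sigma_x\rangle$ is the limit of $\alpha_0^\ell Z(v')/Z(v)$ as the box grows.

Attach four Grassmann variables $\xi^1_y,\dots,\xi^4_y$ to each site. Associate to a horizontal edge the monomial $\mu_e=\xi^1_y\xi^2_{y+(1,0)}$, and to a vertical edge $\mu_e=\xi^3_y\xi^4_{y+(0,1)}$. The classical formula \cite{MW,Samuel} reads
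$$Z(v')=\pm\int\exp\Bigl(\frac12\sum_y\xi_y^{T}\mathsf S\xi_y+\sum_ev'_e\mu_e\Bigr)d\xi,\qquad
\mathsf S=\begin{pmatrix}0&1&-1&-1\\-1&0&1&-1\\1&-1&0&1\\1&1&-1&0\end{pmatrix},$$
with a sign independent of the weights. Write $[\,\cdot\,]$ for the normalised integral with all weights equal to $v$. Then
$$\alpha_0^\ell Z(v')/Z(v)=\Bigl[\prod_{e\in\cE}(\alpha_0+\alpha_1\mu_e)\Bigr].$$
By Wick's theorem, this is the Pfaffian of $\sQ=\alpha_0\mathsf J+\alpha_1\mathsf C$. Here $\mathsf C$ is the covariance matrix of the $2\ell$ variables involved, listed edge by edge, and $\mathsf J$ is block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

An even subset $I$ of these variables consists of the two variables of each edge in some set $\cE'\subset\cE$, and of a set $U$ of unpaired variables. Wick's theorem gives
$$\Pf\sQ_I=\pm\alpha_1^{|U|/2}\Bigl[\prod_{e\in\cE'}(\alpha_0+\alpha_1\mu_e)\prod_{\xi\in U}\xi\Bigr].$$
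Expand in the edge monomials. For a given set $P$ of edges, the integral factorises, up to sign, over the sites. A site contributes either zero or a principal sub-Pfaffian of $\mathsf S$, which is $\pm1$. It contributes zero if it carries an odd number of variables. So only sets $P$ with one prescribed boundary $B$ occur. As $|\alpha_1|\le1$, the modulus of $\Pf\sQ_I$ is at most
$$Z(v)^{-1}\sum_{\partial P=B}v^{|P\triangle\cE'|}\quad(s<1),\qquad Z(v)^{-1}\sum_{\partial P=B}v^{|P|}\quad(s>1).$$
Both quantities are spin correlations of a ferromagnet, hence at most $1$. This proves (1) in the box.

The matrix of the quadratic form is $\mathsf S+v\mathsf B$, where $\mathsf S$ acts site by site and $\mathsf B$ has finite range and norm at most $1$. The singular values of $\mathsf S$ are $\sqrt2\pm1$. So the Neumann series of the inverse converges uniformly in the box, and the covariances tend to those given by Fourier inversion on $\Z^2$. The determinant of the symbol is
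$$(1+v^2)^2-2v(1-v^2)(\cos k_1+\cos k_2)=v(1-v^2)\bigl(m^2+\varrho(k)^2\bigr),$$
and Cramer's rule gives (2).
\end{proof}

\subsection{The Green function}
We call {\em $r$-wave of mass $\mathfrak m$} a function $y\mapsto\int e^{ik\cdot y}d\nu(k)$, where $\nu$ is a complex measure on $\{k\in\C^2:|k|\le Cr\}$ of total variation at most $\mathfrak m$.

\begin{lemma}\label{L::green}
There is a function $g_y(m,L)=g^0_y(m)+Lg^1_y(m)$, holomorphic for $|m|<1/2$, such that $g_y(m)=g_y(m,\log m)$ for $m>0$. As a function of $y$:
\begin{enumerate}
\item $g^1_y(m)$ is an $|m|$-wave of mass $C$;
\item if $2|m|\le r\le1/2$, then $g_y(m,L)$ is the sum of a function bounded by $C\log(1/r)$ and an $r$-wave of mass $C(|L|+\log(1/r))$.
\end{enumerate}
\end{lemma}
\begin{proof}
The part $\varrho>r$ of the integral is holomorphic for $|m|<r$, and it is bounded by $C\log(1/r)$ for $|m|\le r/2$. On the other part, put $2\sin(k_1/2)=\varrho\cos\phi$ and $2\sin(k_2/2)=\varrho\sin\phi$. The function
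$$\Omega_y(\varrho)=\frac1{4\pi^2}\int_0^{2\pi}\frac{e^{ik\cdot y}\,d\phi}{\cos(k_1/2)\cos(k_2/2)}$$
is even and holomorphic in $|\varrho|<2$. For $|\varrho|\le1$ it is a $|\varrho|$-wave of mass $C$. The part $\varrho\le r$ of the integral equals
$$\Omega_y(im)\bigl(\log(r^2+m^2)-2\log m\bigr)+\int_0^r\frac{\Omega_y(\varrho)-\Omega_y(im)}{\varrho^2+m^2}\,2\varrho\,d\varrho .$$
Thus $g^1_y=-2\Omega_y(im)$, and the remaining function $g^0_y$ does not depend on $r$. Cauchy's formula on the circle $|\varrho^2|=4r^2$ shows that the divided difference is an $r$-wave of mass $C/r^2$.
\end{proof}

Replacing $\log m$ by $L$, we obtain a matrix $\sQ(m,L)$. It is antisymmetric, because $\log m$ is not meromorphic at $0$. The function
$$P_x(m,L):=\Pf\sQ(m,L)$$
is holomorphic for $|m|<m_0$ and polynomial in $L$. Hence $\langle\sigma_0\sigma_x\rangle=P_x(m,\log m)$ extends to the Riemann surface of the logarithm.

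\subsection{The growth lemma}\label{SS::growth}
\begin{lemma}\label{L::growth}
For $|m|\le R^{-2/3}$ and $|L|\le R$,
$$\log|P_x(m,L)|\le C\log^3R+CR\log R\,\bigl(|m|R^{2/3}\bigr)^{1/3}.$$
\end{lemma}
\begin{proof}
We start with a remark on ranks. Consider a matrix indexed like $\sQ$ whose entries are, for each pair $(d,d')$, the values at $y-y'$ of an $r$-wave of mass $\mathfrak m$. Replace $e^{ik\cdot(y-y')}$ by its Taylor polynomial of degree less than $D$, where $D\ge CrR$. The resulting matrix has rank at most $4D^2$, and each entry has changed by at most
\begin{equation}\label{E::rank}
2\mathfrak m\,(CrR/D)^D.
\end{equation}

{\em Complex $m$.} Apply Lemma~\ref{L::green}(2) with $r=2R^{-2/3}$, and take for $D$ a large multiple of $R^{1/3}$. The entries of $\sQ(m,L)$ are at most $\exp(CR^{1/3})$. Up to a matrix of rank $CR^{2/3}$, they are at most $CR$. So at most $CR^{2/3}$ singular values exceed $CR^2$, and
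\begin{equation}\label{E::crude}
\log|P_x(m,L)|\le CR\log R .
\end{equation}

{\em Positive $m$.} Put $\mathsf E=\sQ(m,L)-\sQ(m,\log m)$, and take for $D$ a large multiple of $mR+\log R$. By Lemma~\ref{L::pf}(1) and Lemma~\ref{L::green}(2) with $r=2m+1/R$, the entries of $\mathsf E$ are at most $e^{CD}$. By Lemma~\ref{L::green}(1), they are $m$-waves of mass $C(R+|\log m|)$. Since $m|\log m|\le1$, the error \eqref{E::rank} is at most $R^{-3}$.

So all singular values of $\mathsf E$ are at most $e^{CD}$, and all but $4D^2$ of them are at most $4/R^2$. A minor of size $k$ is bounded by the product of the $k$ largest singular values. Hence
$$|\Pf\mathsf E_I|\le e^{CD^3}(2/R)^{|I|}.$$
We now use the expansion $\Pf(\sQ+\mathsf E)=\sum_I\pm\Pf\sQ_{I^c}\Pf\mathsf E_I$ with $\sQ=\sQ(m,\log m)$. Lemma~\ref{L::pf}(1) gives $|P_x(m,L)|\le e^{CD^3}(1+2/R)^{4R}$. Therefore
\begin{equation}\label{E::real}
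\log|P_x(m,L)|\le C\log^3R+CR\,(mR^{2/3})^3 .
\end{equation}

{\em Conclusion.} Fix $L$ and put $\zeta=mR^{2/3}$. On the unit disc slit along $[0,1]$, the function $\Re(-\zeta)^{1/3}$ is harmonic and lies between $\frac12|\zeta|^{1/3}$ and $|\zeta|^{1/3}$. By \eqref{E::crude} and \eqref{E::real}, we have
$$\log|P_x|\le C\log^3R+CR\log R\,\Re(-\zeta)^{1/3}$$
on the circle and on the slit. The maximum principle finishes the proof.
\end{proof}

\subsection{Holomorphic approximants}
We pass to the chart $t=-\log m$.

\begin{definition}\label{D::app}
Let $\alpha>0$. A continuous function $\varphi$, defined for large real $t$, is {\em $\alpha$-approximable} if there is a constant $C$ with the following property. For all $A,T\ge C$, there is a holomorphic function $\varphi_{A,T}$ on
$$D_{A,T}=\{t\in\C:\ \Re t>\alpha\log A+C\log T,\ |t|<T\}$$
such that
\begin{align*}
\log|\varphi_{A,T}(t)|&\le C(\Re t+A+\log^3T)&&\text{on }D_{A,T},\\
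|\varphi(t)-\varphi_{A,T}(t)|&\le Ce^{-AT}&&\text{on }D_{A,T}\cap\R .
\end{align*}
\end{definition}
The constant $C$ may always be increased, so these functions form a vector space.

\begin{proposition}\label{P::app}
The function $S$ is $7/8$-approximable.
\end{proposition}
\begin{proof}
We keep the small shells and extrapolate the large ones from finitely many others. Put
\begin{gather*}
J=\lceil AT^2\rceil,\qquad K=J^{1+\delta/2},\qquad \bar h=J^{-1-\delta},\\
R=T^4/\bar h,\qquad r_0=A^{-7/8}T^{-30}.
\end{gather*}
We consider the points $t$ with $|t|<T$ and $|m|<r_0$. Note that $Rr_0\le K$.

Let $h_1,\dots,h_J\in[1/R,\bar h]$ maximise the modulus of the Vandermonde determinant. Their Lagrange polynomials $\Lambda_i$ are bounded by $1$ on this interval. When the interval is rescaled to $[-1,1]$, the disc $|h|\le1/R$ comes within $5T^{-4}$ of $-1$. Bernstein's inequality $|\Lambda_i|\le|z+\sqrt{z^2-1}|^J$, in the rescaled variable $z$, then gives
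$$|\Lambda_i(h)|\le e^{CJ/T^2}\le e^{CA}\qquad\text{for complex }|h|\le1/R.$$
We define $\Pi(h,y)=\sum_i\Lambda_i(h)\Psi(h_i,y)$ and
\begin{equation}\label{E::approx}
S_{A,T}=\int_0^RG(R',m)\frac{dR'}{R'}+\int_{Rm}^K\Bigl(\frac ym\Bigr)^2\,\Pi\Bigl(\frac my,y\Bigr)\frac{dy}y .
\end{equation}

{\em Real $t$.} By \eqref{E::S}, $S$ is given by the same formula with $\Psi$ in place of $\Pi$ and $\infty$ in place of $K$. By Lemma~\ref{L::sector}, the range $y>K$ contributes at most $Cm^{-2}e^{-cK}$. Interpolation reproduces the polynomial of Lemma~\ref{L::scaling}, so
$$|\Psi(h,y)-\Pi(h,y)|\le(1+Je^{CA})e^{-J}E(y)\qquad(0<h\le1/R,\ y\le K).$$
Since $y\ge m>e^{-T}$, we obtain
$$|S-S_{A,T}|\le J\exp(CA+CT^2-J)\le e^{-AT}.$$

{\em Complex $t$.} In the second integral of \eqref{E::approx}, we go from $Rm$ to $Rr_0$ along a straight segment in the variable $\log y$, and then from $Rr_0$ to $K$ along the real axis. This defines a holomorphic function of $t$. On the whole path $|m/y|\le1/R$, so the bound on $\Lambda_i$ applies.

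Formula \eqref{E::approx} involves only values $f_x(m')$ with $|x|\le2R$ and $|m'|\ge|m|$. On the real part of the path, $0<m'\le K\bar h<m_0$ and $|f_x(m')|\le C|m|^{-1/4}$, since the correlations lie in $[0,1]$. On the complex part of the path, and in the first integral, we have
$$|m'|\le T^4r_0=A^{-7/8}T^{-26},\qquad|\log m'|\le2T .$$
As $R\le CA^{31/30}T^{91/15}$, Lemma~\ref{L::growth} applies with radius $2R$. The second term of its bound is at most
$$CR^{5/4}|m'|^{1/3}\le CA^{31/24-7/24}\,T^{91/12-26/3}\le CA .$$
Hence $|f_x(m')|\le|m|^{-1/4}\exp(CA+C\log^3R)$. The remaining factors in \eqref{E::approx} are $m^{-2}$, $e^{CA}$ and powers of $R$. Since $\log^3R\le C(A+\log^3T)$, the required bound follows.
\end{proof}

\section{Nickel singularities}
\subsection{Statement}
Fix $w_0<2$ close to $2$. It corresponds to a point $m$ of the positive imaginary axis. We approach it from the half-disc along $w=w_0+i\e$, $\e>0$. Let $O$ be the oval
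$$O=\{k\in(-\pi,\pi)^2:\ \cos k_1+\cos k_2=w_0\}.$$

\begin{definition}
We call $w_0$ a {\em Nickel point} if $nk\in q+2\pi\Z^2$ for some $n\in\cN$ and some $k\in O$. The least such $n$ is the {\em order} of $w_0$.
\end{definition}
Taking $k=(q+(0,2\pi))/n$ with $n\in\cN$ large, we see that Nickel points accumulate at $w=2$.

\begin{proposition}\label{P::nickel}
Let $w_0$ be a Nickel point of order $n_0$, and let $j$ be the least integer larger than $(n_0^2-3)/2$. Then
$$\e^{\,j-(n_0^2-3)/2}\,\partial_w^jS(w_0+i\e)$$
has a non-zero limit as $\e\to0^+$.
\end{proposition}
The exponent is the one found by Nickel for the individual integrals \cite{N1,N2}; see also \cite[(3.26)]{ONGP}. As in \cite{TW1} and \cite{GvS}, we isolate one singular term and bound all the others. We do this before summing over the lattice.

\subsection{The saddle point lemma}
Write $\gamma=i\kappa$, so that $\cos\theta+\cos\kappa=w$. For $\Im w>0$ and real $\theta$, $\kappa$ is the principal value of $\arccos(w-\cos\theta)$.

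At $w=w_0$, the upper half of $O$ is the arc $k(\theta)=(\theta,\kappa(\theta))$ with $|\theta|<\theta_*:=\arccos(w_0-1)$. On this arc
$$\kappa'=-\frac{\sin\theta}{\sin\kappa},\qquad\kappa''=-\frac\Delta{\sin^3\kappa},\qquad\Delta:=w_0(1-\cos\theta\cos\kappa)>0 .$$
So for $x\in\cK$, the phase $M\theta+N\kappa$ has exactly one critical point $\theta_x$ on the arc, and it is non-degenerate. It is given by
$$x=r(\sin\theta_x,\sin\kappa(\theta_x)),\qquad r>0,$$
and it ranges over an interval $[-\theta_1,\theta_1]$ with $\theta_1<\theta_*$. The critical point $\theta_x(w)$ and the critical value $p(x,w)$ continue holomorphically to $w$ near $w_0$. The function $p$ is homogeneous of degree one in $x$. With $p(x)=p(x,w_0)$, we have
\begin{equation}\label{E::p}
\nabla p(x)=k(\theta_x),\qquad p(x,w_0+i\e)=p(x)-i\e r+O(\e^2|x|).
\end{equation}

\begin{lemma}\label{L::saddle}
There are a disc around $w_0$ and functions $a_n(x,w)$, smooth in $x\in\cK$ and holomorphic in this disc, such that
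$$f_x^{(n)}=e^{-inp(x,w)}a_n(x,w)$$
for lattice points $x\in\cK$ and $w=w_0+i\e$ in the disc. Moreover:
\begin{enumerate}
\item $|\partial_x^ba_n|\le C_{n,b}|x|^{-n^2/2-|b|}$ for every multi-index $b$;
\item for each fixed $n_1$, we have $|a_n|\le C^n(n!)^{-1/2}|x|^{-n_1^2/2}$ for all $n\ge n_1$;
\item $a_n(x,w_0)\sim c_ne^{-i\pi n^2/4}(r\Delta)^{-n^2/2}$ as $|x|\to\infty$, where $c_n>0$ and $\Delta$ is evaluated at $\theta_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{L::contour} of the appendix, we may integrate over a contour through $\theta_x$ along which the phase is damped. We translate this contour by $\theta_x(w)-\theta_x$. We parametrise it by $z\in[-\pi,\pi]$, the critical point being at $z=0$.

The function $\Phi(z)=i(M\theta+N\kappa-p(x,w))$ is homogeneous of degree one in $x$, and vanishes to second order at $z=0$. The quotient $\Phi/(|x|z^2)$ is continuous in $z$, $w$ and $x/|x|$. At $w=w_0$ its real part is positive, by Lemma~\ref{L::contour}(3). So $\Re\Phi\ge c|x|z^2$ for $w$ near $w_0$. For all $x\in\cK$ we define
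$$a_n=\frac1{n!}\int_{[-\pi,\pi]^n}\prod_{i<j}H_{ij}^2\prod_j\frac{e^{-\Phi(z_j)}\,\theta'(z_j)\,dz_j}{2\pi i\sin\kappa_j}.$$
Each $H_{ij}$ is the product of $z_i-z_j$ with a smooth function, homogeneous of degree zero in $x$. Also
$$|\partial_x^be^{-\Phi}|\le C_b|x|^{-|b|}e^{-c|x|z^2}.$$
Rescaling the $z_j$ by $|x|^{-1/2}$ proves (1).

For (2), we keep the factors $(z_i-z_j)^2$ with $i,j\le n_1$. We bound the factors with $i\le n_1<j$ by constants, and we apply \eqref{E::Hadamard} to the last $n-n_1$ variables.

For (3), we use the same rescaling and dominated convergence. Near the critical point,
$$H_{ij}^2\sim-\frac{(\theta_i-\theta_j)^2}{4\sin^2\kappa},\qquad\Phi\sim-\frac i2N|\kappa''|(\theta-\theta_x)^2 .$$
The Gaussian integral is a positive multiple of $e^{i\pi n^2/4}(N|\kappa''|)^{-n^2/2}$. The prefactors give a positive multiple of $i^{-n^2}(\sin\kappa)^{-n^2}$. Finally $N|\kappa''|\sin^2\kappa=r\Delta$.
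\end{proof}

\subsection{Proof of Proposition~\ref{P::nickel}}
Write $S=\sum_{n\in\cN}S_n$, where $S_n=\sum_x\psi(x)e^{iq\cdot x}f^{(n)}_x$. By Cauchy's inequalities, the estimates (1) and (2) of Lemma~\ref{L::saddle} also hold for the derivatives in $w$, on a smaller disc. By \eqref{E::p}, we have $|e^{-inp(x,w)}|\le e^{-cn\e|x|}$.

{\em The terms $n>n_0$.} We apply (2) with $n_1=n_0+2$ and get
$$\sum_{n>n_0}|\partial_w^jS_n|\le C\sum_{x\ne0}|x|^{\,j-(n_0+2)^2/2}.$$
This is finite, because $j\le(n_0^2-1)/2$.

{\em The terms $n\le n_0$.} Let $b_\e(x)$ be the function
$$\psi(x)\,e^{inp(x)}\,\partial_w^j\bigl(e^{-inp(x,w)}a_n(x,w)\bigr)\big|_{w=w_0+i\e},$$
cut off smoothly inside the unit disc so that it vanishes near $0$. With $d=j-n^2/2$, we have uniformly in $\e$
$$|\partial_x^bb_\e|\le C_b|x|^{d-|b|}e^{-c\e|x|}.$$
Poisson summation gives
$$\partial_w^jS_n=\sum_{\xi\in q+2\pi\Z^2}\int e^{i(\xi\cdot x-np(x))}b_\e(x)\,dx .$$
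If $\xi$ is not on the arc $nk([-\theta_1,\theta_1])$, then $|\xi-n\nabla p|\ge c(1+|\xi|)$ on $\cK$. Each integration by parts then gains a factor $|x|^{-1}(1+|\xi|)^{-1}$. So these terms have a bounded sum. In particular, $\partial_w^jS_n$ is bounded for $n<n_0$.

There remain $n=n_0$ and finitely many frequencies $\xi=nk(\theta_0)$. The directions $\theta_x$ away from $\theta_0$ again give a bounded contribution. Near $\theta_0$ we use the coordinates $x=r(\sin\theta,\sin\kappa(\theta))$, whose Jacobian is $r\Delta/\sin\kappa$. The phase becomes $-nr\Theta(\theta)$, where
$$\Theta(\theta)=(\sin\theta,\sin\kappa(\theta))\cdot(k(\theta)-k(\theta_0)).$$
We have $\Theta(\theta_0)=\Theta'(\theta_0)=0$ and $\Theta''(\theta_0)=\Delta/\sin^2\kappa>0$. Let $x_0$ be the point with coordinates $(1,\theta_0)$. By the stationary phase formula, the integral in $\theta$ is
$$e^{-i\pi/4}\Bigl(\frac{2\pi r\Delta}n\Bigr)^{1/2}b_\e(rx_0)+O\bigl(r^{d-1/2}e^{-c\e r}\bigr).$$
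When $\e\to0$ with $\e r$ fixed, \eqref{E::p} and Lemma~\ref{L::saddle}(3) give
$$b_\e(rx_0)=\psi(x_0)\,(inr)^j\,c_ne^{-i\pi n^2/4}(r\Delta)^{-n^2/2}e^{-n\e r}(1+o(1)).$$
Since $d+3/2>0$, we may integrate in $r$ by dominated convergence. The contribution of $\xi$ is
$$\e^{-d-3/2}\Bigl(c_\xi\,\psi(x_0)\,i^je^{-i\pi(n^2+1)/4}+o(1)\Bigr),\qquad c_\xi>0 .$$
All these coefficients lie on the same ray, so they cannot cancel. The set of $k\in O$ with $nk\in q+2\pi\Z^2$ is non-empty and invariant under $\iota$. The vector $x_0$ is the outward normal to $O$ at $k(\theta_0)$, and $\sum_l\psi\circ\iota^l>0$. Hence $\psi(x_0)>0$ for at least one $\xi$.\qed

\section{Quasi-analyticity and divergence}
\subsection{The divergence theorem}
\begin{definition}
A {\em log-power series} is a formal sum
$$\sum_ic_i|\tau|^{\nu_i}(\log|\tau|)^{l_i}$$
with real exponents $\nu_i\to+\infty$ and integers $0\le l_i\le C(1+|\nu_i|)$. It is {\em convergent} if $\sum_i|c_i|r^{\nu_i}<\infty$ for some $r>0$. It is {\em asymptotic} to $\chi$ if, for every $\nu$, the sum of its terms with $\nu_i\le\nu$ differs from $\chi$ by $O(|\tau|^\nu)$.
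\end{definition}

\begin{theorem}\label{T::main}
Let $q=0$ or $q=(\pi,\pi)$. No convergent log-power series is asymptotic to $\chi$ as $\tau\to0^+$. The same holds as $\tau\to0^-$.
\end{theorem}

\begin{corollary}
In any expansion of the form \eqref{E::ONGP}, the coefficients of $B_{\rm af}$ are not bounded by a geometric sequence. For each sign, the same is true of at least one of $F_\pm$ and $B_{\rm f}$.
\end{corollary}

The theorem rests on the following statement, which takes the place of the quasi-analyticity theorem of \cite[\S5]{GvS}.

\begin{theorem}\label{T::qa}
Let $\varphi$ be holomorphic in a half-disc $\Re m>0$, $|m|<m_1$, and satisfy the bound \eqref{E::growthS} in each proper subsector. Assume that $\varphi(e^{-t})$ is $\alpha$-approximable with $\alpha<1$. If $\varphi(m)=O(m^\nu)$ as $m\to0^+$ for every $\nu$, then $\varphi=0$.
\end{theorem}

\subsection{The flatness lemma}
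\begin{lemma}\label{L::flat}
Let $\varphi$ be $\alpha$-approximable, and assume that $\varphi(t)=O(e^{-\nu t})$ for every $\nu$. If $0<b<1/\alpha$, then $|\varphi(t)|\le\exp(-e^{bt})$ for large $t$.
\end{lemma}
\begin{proof}
It suffices to treat $e^{-Ct}\varphi$, since $b$ may be increased slightly. So we may drop the term $\Re t$ in Definition~\ref{D::app}. Fix a large $t_1$ such that $|\varphi|\le1$ on $[t_1,\infty)$. For large $A$, the maximum
$$W=\max_{t\ge t_1}|\varphi(t)|\,e^{A(t-\sqrt t)}$$
is attained at some point $t_*$. We claim that
\begin{equation}\label{E::W}
\log W\le\alpha A\log A+C'A,
\end{equation}
where $C'$ does not depend on $A$. The lemma follows on taking $A=e^{bt}$, since then
$$\log|\varphi(t)|\le-A\bigl((1-\alpha b)t-\sqrt t-C'\bigr).$$

Put $T=t_*^4$, $t_0=\alpha\log A+C\log T$ and $g=C(A+\log^3T)$, where $C$ is the constant of Definition~\ref{D::app}. If $t_*\le t_0$, then $\log W\le A(t_0-\sqrt{t_*})$. This gives \eqref{E::W}, because $4C\log t_*-\sqrt{t_*}$ is bounded above.

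Assume now that $t_*>t_0$. On the half-disc $\Re z>0$, $|z|<T/2$, consider the subharmonic function
$$V(z)=\log|\varphi_{A,T}(t_0+z)|-g+A\Re z .$$
It satisfies $V\le A\Re z$. So $V\le AT$ everywhere, and $V\le0$ on the imaginary axis.

For real $z$, the definition of $W$ and the inequality $W\le e^{At_*}$ give
$$\log|\varphi(t_0+z)|\le2A\sqrt T-Az.$$
As $|\varphi-\varphi_{A,T}|\le Ce^{-AT}$, we get $V\le3A\sqrt T$ on the real axis.

In each of the two quarter discs, the harmonic measure of the circular arc seen from $z$ is $O(|z|^2/T^2)$. Hence $V\le C'A\sqrt T$ on the half-circle $|z|=T^{3/4}$. In the half-disc bounded by this half-circle, the harmonic measure of the arc is $O(|z|/T^{3/4})$. Since $t_*-t_0\le T^{1/4}$, we obtain $V(t_*-t_0)\le C'A$. Therefore
$$W\le\exp\bigl(g+At_0+C'A-A\sqrt{t_*}\bigr)+C .$$
Finally, $4CA\log t_*+64C\log^3t_*-A\sqrt{t_*}\le C'A$, which proves \eqref{E::W}.
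\end{proof}

\subsection{Proof of Theorem~\ref{T::qa}}
Choose $1<b'<b<1/\alpha$ and put $\zeta=m^{-b'}$. A half-plane $\Re\zeta>\zeta_0$, with $\zeta_0$ large, corresponds to a part of the proper subsector $|\arg m|<\pi/2b'$. On it, the function $\varphi\,e^{-\sqrt\zeta}$ is holomorphic and bounded.

By Lemma~\ref{L::flat}, this function is at most $\exp(-\zeta^{b/b'})$ for large real $\zeta$. A bounded holomorphic function on a half-plane which decays faster than every exponential along the real axis is zero. This is the Phragm\'en--Lindel\"of form of Watson's lemma. Hence $\varphi=0$.\qed

\subsection{Proof of Theorem~\ref{T::main}}
Suppose that a convergent log-power series is asymptotic to $\chi$, and let $\hat\chi$ be its sum. If $\nu_i\ge0$ and $|\log\tau|\ge1$, then
$$|\tau^{\nu_i}(\log\tau)^{l_i}|\le\bigl(|\tau|\,|\log\tau|^C\bigr)^{\nu_i}|\log\tau|^C .$$
Moreover $\log|\tau|+t$ is a holomorphic function of $m$ at $0$. It follows that $\hat\chi$ extends holomorphically to a region
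$$\Re t>C\log(2+|t|),$$
where it is $O(e^{C\Re t})$. The same estimate shows that $\chi-\hat\chi=O(m^\nu)$ for every $\nu$.

The function $\hat S=(\hat\chi-1+\cM^2)/\fp$ is holomorphic in such a region too, with a bound of the same type. It is $7/8$-approximable, being its own approximant. By \eqref{E::S}, \eqref{E::growthS} and Proposition~\ref{P::app}, the difference $S-\hat S$ satisfies the hypotheses of Theorem~\ref{T::qa}. Hence $S=\hat S$ in a half-disc.

The function $\hat S$ is holomorphic near every point $m=i\mu$ with $\mu>0$ small. So all derivatives of $S$ stay bounded along $w=w_0+i\e$, for every $w_0<2$ close enough to $2$. Nickel points accumulate at $2$, and this contradicts Proposition~\ref{P::nickel}.\qed

\appendix
\section{The contour of integration}
We keep the notation of the fourth section. For $x\in\cK$ and a small constant $\lambda>0$, let $\Gamma_x$ be the $2\pi$-periodic contour
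$$\theta=u+i\lambda\omega(u),\qquad\omega(u)=\sin\frac{u-\theta_x}2\,\cos\frac u2 .$$
On $(-\pi,\pi)$, the function $\omega$ has the sign of $u-\theta_x$.

\begin{lemma}\label{L::contour}
For a suitable $\lambda$, the following hold uniformly in $x\in\cK$.
\begin{enumerate}
\item If $x\in\Z^2$ and $w=w_0+i\e$ with $\e>0$ small, then the real contour in $f_x^{(n)}$ may be replaced by $\Gamma_x$.
\item The functions $\kappa$, $1/\sin\kappa$ and $H_{ij}$ extend holomorphically, and boundedly, to points $\theta$, $\theta_i$, $\theta_j$ near $\Gamma_x$ and $w$ near $w_0$.
\item At $w=w_0$, we have $\Im(M\theta+N\kappa)\le-c|x|(u-\theta_x)^2$ on $\Gamma_x$ for $|u-\theta_x|\le\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $u\in[-\pi,\pi]$. We first choose a small $\eta>0$, and then $\lambda$ much smaller. Put $\zeta=w-\cos\theta=\cos\kappa$, so that
$$\Im\zeta=\Im w+\sin u\,\sinh(\Im\theta).$$

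Move the contour linearly from the real axis to $\Gamma_x$. For $|u|\ge\theta_*-\eta$ we have $\omega(u)\sin u\ge0$, hence $\Im\zeta\ge\e$. For $|u|\le\theta_*-\eta$, the point $\zeta$ stays close to a compact subset of $(-1,1)$. So $\kappa=\arccos\zeta$ remains holomorphic, with $0<\Re\kappa<\pi$. Neither $\sin\kappa$ nor $\sin\frac12(\kappa_i+\kappa_j)$ vanishes, and Cauchy's theorem gives (1).

On $\Gamma_x$ at $w=w_0$, we still have $0<\Re\kappa<\pi$, except at $u=\pm\pi$. There $\zeta=w_0+1$, so $\Re\kappa=0$ and $\Im\kappa<0$. The denominators again do not vanish, and (2) follows by compactness.

By periodicity, it suffices to prove the inequality in (3) for $u\in[-\pi,\pi]$. We distinguish three cases.

If $|u|\le\theta_*-\eta$, then $\kappa$ is holomorphic near $u$ and real on the real axis. Hence
$$\Im(M\theta+N\kappa)=\lambda\omega(u)\bigl(M+N\kappa'(u)\bigr)+O\bigl(|x|\lambda^3|\omega(u)|^3\bigr).$$
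As $\kappa''<0$, the first term is at most $-c\lambda|x|(u-\theta_x)^2$, and it dominates the second.

If $\bigl||u|-\theta_*\bigr|\le\eta$, then $\Im\zeta\ge c\lambda$ and $|\kappa|\le C\sqrt\eta$, with constants independent of $\eta$. The identity $\Im\zeta=\sin(\Re\kappa)\sinh(-\Im\kappa)$ gives
$$-\Im\kappa\ge c\lambda/\sqrt\eta\ge3\lambda.$$
Since $|M\Im\theta|\le2N\lambda$, we get $\Im(M\theta+N\kappa)\le-N\lambda$.

If $|u|\ge\theta_*+\eta$, then $-\Im\kappa$ is bounded below by a positive constant depending only on $\eta$ and $w_0$. This constant exceeds $3\lambda$, and we conclude in the same way.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bernstein} S. Bernstein, \emph{Le\c cons sur les propri\'et\'es extr\'emales et la meilleure approximation des fonctions analytiques d'une variable r\'eelle}, Gauthier-Villars, 1926.
\bibitem{CGNP} Y. Chan, A.J. Guttmann, B.G. Nickel and J.H.H. Perk, \emph{The Ising susceptibility scaling function}, J. Stat. Phys. \textbf{145} (2011), 549--590.
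\bibitem{GvS} M. Garay and D. van Straten, \emph{A new class of Borel monogenic functions}, arXiv:2410.04583.
\bibitem{GE} A.J. Guttmann and I.G. Enting, \emph{Solvability of some statistical mechanical systems}, Phys. Rev. Lett. \textbf{76} (1996), 344--347.
\bibitem{Ilyashenko} Yu.S. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Transl. Math. Monogr., vol.~94, Amer. Math. Soc., 1991.
\bibitem{McCoy} B.M. McCoy, \emph{The romance of the Ising model}, arXiv:1111.7006.
\bibitem{MW} B.M. McCoy and T.T. Wu, \emph{The two-dimensional Ising model}, Harvard University Press, 1973.
\bibitem{MPW} E.W. Montroll, R.B. Potts and J.C. Ward, \emph{Correlations and spontaneous magnetization of the two-dimensional Ising model}, J. Math. Phys. \textbf{4} (1963), 308--322.
\bibitem{N1} B. Nickel, \emph{On the singularity structure of the 2D Ising model susceptibility}, J. Phys. A \textbf{32} (1999), 3889--3906.
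\bibitem{N2} B. Nickel, \emph{Addendum to `On the singularity structure of the 2D Ising model susceptibility'}, J. Phys. A \textbf{33} (2000), 1693--1711.
\bibitem{ONGP} W.P. Orrick, B. Nickel, A.J. Guttmann and J.H.H. Perk, \emph{The susceptibility of the square lattice Ising model: new developments}, J. Stat. Phys. \textbf{102} (2001), 795--841.
\bibitem{Palmer} J. Palmer, \emph{Planar Ising correlations}, Birkh\"auser, 2007.
\bibitem{PT} J. Palmer and C.A. Tracy, \emph{Two-dimensional Ising correlations: convergence of the scaling limit}, Adv. in Appl. Math. \textbf{2} (1981), 329--388.
\bibitem{Samuel} S. Samuel, \emph{The use of anticommuting variable integrals in statistical mechanics. I}, J. Math. Phys. \textbf{21} (1980), 2806--2814.
\bibitem{TW1} C.A. Tracy and H. Widom, \emph{On the diagonal susceptibility of the two-dimensional Ising model}, J. Math. Phys. \textbf{54} (2013), 123302.
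\bibitem{TW2} C.A. Tracy and H. Widom, \emph{On the singularities in the susceptibility expansion for the two-dimensional Ising model}, J. Stat. Phys. \textbf{156} (2014), 1125--1135.
\bibitem{WMTB} T.T. Wu, B.M. McCoy, C.A. Tracy and E. Barouch, \emph{Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region}, Phys. Rev. B \textbf{13} (1976), 316--374.
\bibitem{Yamada} K. Yamada, \emph{On the spin-spin correlation function in the Ising square lattice and the zero field susceptibility}, Prog. Theor. Phys. \textbf{71} (1984), 1416--1418.
\end{thebibliography}
\end{document}
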